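\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\E}{\mathbf E}
\newcommand{\si}{\sigma}
\newcommand{\caC}{\mathcal C}
\newcommand{\caD}{\mathcal D}
\newcommand{\caH}{\mathcal H}
\newcommand{\caK}{\mathcal K}
\newcommand{\caN}{\mathcal N}
\newcommand{\caX}{\mathcal X}
\newcommand{\sfA}{\mathsf A}
\newcommand{\frj}{\mathfrak j}
\newcommand{\frd}{\mathfrak d}
\newcommand{\frb}{\mathfrak b}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dist}{\operatorname{dist}}

\title{The sound cone of a conservative lattice gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
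Correlations in a finite-range lattice gas spread at bounded speed, but the standard bound on that speed ignores hydrodynamics. We prove that the true bound is the speed of sound: equilibrium correlations are exponentially small outside the convex hull of the characteristic velocities, and no smaller convex set will do. This holds for gases with a product equilibrium, in every dimension and for any number of conservation laws, without reversibility or attractiveness. The reason is that the foremost site on which an observable depends moves like a single sound wave. For supersonic flows we deduce an invariance principle and the current statistics predicted by ballistic fluctuation theory.
\end{abstract}

\section{Introduction}

Our lattice gases have configurations $\si=(\si(x))_{x\in\Z^d}$, with each $\si(x)$ in a finite set $S$. The pattern in any translate of a fixed box is replaced by another one, at a rate depending on the two patterns. Certain sums $\sum_x\xi(\si(x))$ are conserved and a product measure $\nu$ is invariant. The process $\si_t$ is always started from $\nu$.

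An example to keep in mind has several species on $\Z$, species $a$ having a velocity $w(a)$. Distinct neighbours $ab$ turn into $ba$ at rate $\kappa(ab,ba)$, where
\begin{equation}\label{eq:example}
\kappa(ab,ba)-\kappa(ba,ab)=w(a)-w(b),\qquad \kappa(ab,ba)+\kappa(ba,ab)>0 .
\end{equation}
Two species give the asymmetric simple exclusion process (ASEP). Three species with $w=-1,0,1$ give the Leroux model of \cite{FT}.

There are two natural candidates for the speed at which correlations travel. One comes from counting chains of clock rings \cite{Lig} and is the classical analogue of the Lieb--Robinson velocity \cite{LR}. The other comes from the linearized Euler equations, whose characteristic velocities span a compact convex set $\caK\subset\R^d$, defined in \eqref{eq:K}. For $d=1$, $\caK$ is the interval between the smallest and the largest characteristic speed. The two can be far apart: adding fast symmetric stirring increases the first speed and leaves $\caK$ unchanged.

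Fluctuating hydrodynamics predicts that correlations are confined to the \emph{sound cone} $\{x\in t\caK\}$, see \cite{FSS,Spo}. Rapid decay along non-characteristic rays is also a working hypothesis of ballistic fluctuation theory \cite{DM}. The problem is to prove exponential decay in the region between the two cones. Writing $\tau_x$ for translation by $x$, we show the following.

\begin{theorem}[Sound Cone]\label{T:cone}
Consider a lattice gas satisfying Assumptions \ref{A:prod} and \ref{A:exch}. There is $c>0$ such that for all local functions $f,g$, all $t>0$ and all $x\in\Z^d$,
\[
\big|\Cov\big(f(\si_0),\tau_xg(\si_t)\big)\big|\le C_{f,g}\exp\Big(-c\min\Big\{r,\frac{r^4}{t^3}\Big\}\Big),\qquad r=\dist(x,t\caK).
\]
The statement becomes false if $\caK$ is replaced by a closed convex set that does not contain $\caK$.
\end{theorem}

Correlations thus decay exponentially along every ray outside the cone, and the edge of the cone has width at most $t^{3/4}$. We do not claim that this width is optimal; for $d=1$ one generically expects $t^{2/3}$. We prove nothing about rays inside the cone. When $0\notin\caK$, the method also gives a spectral gap in a suitable norm. From it we obtain an invariance principle, stability under weak defects and, for $d=1$, an exact formula for all scaled cumulants of the currents.

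The plan of the proof comes from the work of Crawford and De Roeck \cite{CD} on push-tagged particles in the Toom interface. They split a conditional expectation into martingale increments indexed by space. Each increment is bounded by the probability that a discrepancy reaches the observer, and the extremal discrepancy is shown to travel at a speed different from the observer's. We keep their idea of following only the extremal point of dependence and comparing its speed with that of the observer. In a non-attractive gas discrepancies multiply, so we define this point without a coupling, through an orthogonal decomposition of $L^2(\nu)$. The new observation is that the empty space ahead of it forces it to be isolated and to carry only conserved quantities. Its velocity can then be computed.

We close with earlier results. For attractive models with one conservation law, the two-point function is proportional to the law of a second-class particle. This gives moment and tail bounds with the exponent $2/3$ for the nearest-neighbour ASEP \cite{BS,LS}, and transience and invariance principles for additive functionals of finite-range exclusion on $\Z$ \cite{SS}. For the planar ASEP see also \cite{Mou}. Attractiveness is, however, a restrictive condition \cite{GS}, and systems with several conservation laws generally lack it \cite{FT}. For reversible zero-range dynamics, where $\caK=\{0\}$, localization estimates based on weighted martingale increments appear in \cite{JLQY}. For general short-range spin systems there are hydrodynamic projection theorems \cite{Doy} and ergodicity along almost every ray \cite{AD}, but these concern averaged correlations and give no rate. To our knowledge, exponential decay up to the sound cone was open for non-reversible gases that are neither exactly solvable nor reducible to attractive ones.

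Several tools are borrowed. The orthogonal decomposition is the one used for exclusion processes in \cite{LY}. Conjugation by an exponential weight is Davies' method \cite{Dav}, and our commutator bound is in the spirit of \cite{Mourre}. The norm in Section \ref{S:super} is modelled on the anisotropic norms of hyperbolic dynamics \cite{BKL}.

\subsection{Preliminaries: the Dynamics on $\Z^d$}

Fix $R\ge2$ and let $Q=\{0,\dots,R-1\}^d$ and $Q_y=y+Q$. Fix rates $\kappa(\alpha,\beta)\ge0$ for $\alpha,\beta\in S^Q$. Let $\si^{y,\beta}$ be $\si$ with the pattern in $Q_y$ replaced by $\beta$. The generator is
\[
L=\sum_{y\in\Z^d}L_y,\qquad L_yu(\si)=\sum_\beta\kappa(\si|_{Q_y},\beta)\big(u(\si^{y,\beta})-u(\si)\big).
\]
A replacement with positive rate is called a \emph{move}. A function is \emph{local} if it depends on finitely many sites, and $\tau_yu(\si)=u(\si(\cdot+y))$. For $\xi:S\to\R$ we write $\xi_x=\xi(\si(x))$.

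The generator defines a Feller semigroup $P_t$. If $\nu$ is invariant, then $P_t$ is a strongly continuous contraction semigroup on $L^2(\nu)$, and the local functions are a core for its generator \cite[Theorem I.3.9, Proposition IV.4.1]{Lig}. The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\nu)$. Constants $c,C$ may change from line to line. Until Section \ref{S:adj} they depend only on the model, unless indicated otherwise.

\section{Statement of Results and the Key Lemma}

\begin{assumption}[Product equilibrium]\label{A:prod}
The measure $\nu=\pi^{\otimes\Z^d}$ is invariant, where $\pi$ is a probability measure with full support on $S$.
\end{assumption}

\begin{assumption}[Exchange]\label{A:exch}
There is a finite set $\Lambda$ with the following property. In every configuration, the values at $0$ and at any given neighbour of $0$ can be exchanged, with no other net change, by a finite sequence of moves and reversed moves in boxes contained in $\Lambda$.
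\end{assumption}

Besides \eqref{eq:example}, these assumptions cover irreducible finite-range exclusion in any dimension. They also cover speed-change models with Bernoulli equilibria, such as exclusion on $\Z$ with jumps $x\to x+1$ at rate $1+\delta(1-\si(x-1)-\si(x+2))$, where $|\delta|<1$.

Let $L_0^2(\pi)$ be the space of mean-zero functions on $S$. The \emph{conserved quantities} form the subspace
\[
\caC=\Big\{\xi\in L^2_0(\pi):\ \textstyle\sum_{x\in Q}\xi_x\text{ is unchanged by every move in }Q\Big\},
\]
which we take to be nonzero. For $\xi,\zeta\in\caC$ define the $\R^d$-valued current and flux Jacobian
\[
\frj_\xi=L_0\sum_{x\in Q}x\,\xi_x,\qquad \sfA(\xi,\zeta)=\sum_{z\in Q}\nu(\frj_\xi\,\zeta_z).
\]
If $\nu_\zeta$ is the product measure with marginal proportional to $e^\zeta\pi$, then $\sfA(\xi,\zeta)$ is the derivative of $\nu_{s\zeta}(\frj_\xi)$ at $s=0$. In example \eqref{eq:example} it equals $\pi\big((w-\pi(w))\xi\zeta\big)$. We set
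\begin{equation}\label{eq:K}
\caK=\operatorname{conv}\{\sfA(\xi,\xi):\xi\in\caC,\ \pi(\xi^2)=1\},\qquad h(p)=\max_{v\in\caK}p\cdot v .
\end{equation}
The form $\sfA$ is symmetric (see \cite{TV}). Indeed, $\sfA(\xi,\zeta)=\sum_{x,z}x\,\nu(L_0(\xi_x\zeta_z))$, whence $\sfA(\xi,\zeta)-\sfA(\zeta,\xi)=\sum_kk\,\nu(L(\xi_k\zeta_0))=0$. For a unit vector $e$, the number $h(e)$ is therefore the top eigenvalue of $e\cdot\sfA$, that is, the largest characteristic speed in direction $e$.

The bound in Theorem \ref{T:cone} follows from a stronger one, in which the observables may depend on entire half-spaces.

\begin{theorem}[Domain of Dependence]\label{T:dom}
There is $c>0$ with the following property. Let $e$ be a unit vector, $s\in\R$ and $r,t>0$. If $g\in L^2(\nu)$ depends only on the sites with $e\cdot x\ge s+h(e)t+r$, then
\[
\big\|P_tg-\nu\big(P_tg\,\big|\,\si(x):e\cdot x>s\big)\big\|\le\exp\big(-c\min\{r,r^4/t^3\}\big)\,\|g\| .
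\]
\end{theorem}

\begin{theorem}[Sharpness]\label{T:sharp}
Let $e$ be a unit vector, and let $\xi\in\caC$ satisfy $\pi(\xi^2)=1$ and $e\cdot\sfA(\xi,\xi)=h(e)$. For every $v<h(e)$,
\[
\liminf_{t\to\infty}\sum_{x:\,e\cdot x>vt}\big|\langle\xi_0,P_t\xi_x\rangle\big|>0 .
\]
\end{theorem}

We call the flow \emph{supersonic} if $0\notin\caK$. A \emph{local functional} is a process
\[
X_t=\int_0^tf(\si_s)\,ds+\sum_{\text{moves up to time }t}g(y,\alpha,\beta),
\]
where $f$ is local, the move $(y,\alpha,\beta)$ replaces $\alpha$ by $\beta$ in $Q_y$, and $g$ vanishes for all but finitely many $y$. For $d=1$, an example is the net amount $J_t(\xi)$ of $\xi\in\caC$ carried from $(-\infty,0]$ to $[1,\infty)$.

\begin{theorem}[Supersonic Flow]\label{T:super}
Suppose that $v_*=\min_{v\in\caK}e\cdot v>0$ for a unit vector $e$.
\begin{enumerate}
\item For every local functional, $(X_{nt}-\E X_{nt})/\sqrt n$, $t\in[0,1]$, converges in distribution on Skorohod space to a (possibly zero) multiple of Brownian motion. The limit $\lim_tt^{-1}\log\E e^{zX_t}$ exists and is analytic near $z=0$.
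\item If $d=1$ and $e=1$, then for all $\xi$ in a neighbourhood of $0$ in $\caC$,
\begin{equation}\label{eq:fcs}
\lim_{t\to\infty}\frac1t\log\E e^{J_t(\xi)}=\int_0^1\nu_{s\xi}(\frj_\xi)\,ds .
\end{equation}
\item Fix finitely many boxes and change their rates by a sufficiently small amount, not necessarily respecting the conservation laws. The law of the modified process converges to an invariant measure $\mu$, exponentially fast on local functions, and $\mu(f)$ is analytic in the modified rates for local $f$. If a local $f$ depends only on sites with $e\cdot x\le-s\le0$, then $|\mu(f)-\nu(f)|\le Ce^{-cs}\|f\|$.
\end{enumerate}
\end{theorem}

Formula \eqref{eq:fcs} is the extended fluctuation relation of \cite{BD}, which \cite{DM} predicts for generic systems whose characteristic speeds have a common sign. Its second-order term says that $\operatorname{Var}J_t(\xi)\sim\sfA(\xi,\xi)t$. For ASEP this is a theorem of Ferrari and Fontes \cite{FF}.

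\subsection{The Key Lemma}

For finite $A\subset\Z^d$, let $\caH_A$ be the span of the products $\prod_{x\in A}\zeta^{(x)}_x$ with $\zeta^{(x)}\in L_0^2(\pi)$. Then $L^2(\nu)=\bigoplus_A\caH_A$, and we write $u=\sum_Au_A$. A function $F(A)$ acts as an operator by $Fu=\sum_AF(A)u_A$.

For a unit vector $e$, the \emph{front} of $A$ is at
\[
B_e(A)=\max_{x\in A}e\cdot x,\qquad B_e(\emptyset)=-\infty .
\]
The part of $u$ with $B_e(A)\le s$ is the conditional expectation of $u$ given the sites with $e\cdot x\le s$. Thus $B_e$ labels martingale increments, and it takes the place of the extremal discrepancy of \cite{CD}.

Call $\phi\in C^1(\R)$ \emph{$\theta$-slow} if $|\phi'|\le\theta$ and $\phi'$ is $\theta^2$-Lipschitz. Given $\theta$-slow functions $\phi_+,\phi_-$, define for $A\ne\emptyset$
\begin{equation}\label{eq:PhiH}
\begin{aligned}
\Phi(A)&=\phi_+(B_e(A))+\phi_-(B_{-e}(A)),\\
H(A)&=h\big(-\phi_+'(B_e(A))\,e\big)+h\big(\phi_-'(B_{-e}(A))\,e\big).
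\end{aligned}
\end{equation}

\begin{lemma}\label{L:key}
There are $\theta_0\in(0,1]$ and $C$ such that for $0<\theta\le\theta_0$, all $e,\phi_\pm$ as above and all local $u$ with $\nu(u)=0$,
\[
\langle u,e^{\Phi}Le^{-\Phi}u\rangle\le\langle u,Hu\rangle+C\theta^{4/3}\|u\|^2 .
\]
\end{lemma}

In words, the two fronts of an evolving observable move with velocities in $-\caK$. The next two sections prove this.

\section{Bounds on the generator and the Dirichlet form}

The individual terms $L_y$ need not preserve $\nu$, so a single term can move the front arbitrarily far. We first remove this effect, which cancels in the sum over $y$. Let
\[
\frd(\alpha)=\sum_\beta\Big(\kappa(\beta,\alpha)\frac{\nu(\beta)}{\nu(\alpha)}-\kappa(\alpha,\beta)\Big),\qquad\frd_y=\tau_y\frd .
\]
Write $\langle\cdot\rangle_I$ for integration over the spins in $I$. Then $\langle L_yu\rangle_{Q_y}=\langle\frd_yu\rangle_{Q_y}$, and in particular $\nu(\frd)=0$. Since $\nu(Lu)=0$ for every $u\in\caH_I$, we have
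\begin{equation}\label{eq:inv}
\sum_y(\frd_y)_I=0\qquad\text{for every finite }I .
\end{equation}

\begin{lemma}[Local decomposition]\label{L:M}
There are operators $M_y$, translates of one another and acting only on the spins in $Q_y$, such that $L=\sum_yM_y$ on local functions and
\[
M_y1=0,\qquad\langle M_yu\rangle_{Q_y}=0,\qquad
\langle\xi_x,M_y\xi_{x'}\rangle=\langle\xi_x,L_y\xi_{x'}\rangle\quad\text{for }\xi\in L_0^2(\pi).
\]
\end{lemma}

\begin{proof}
Let $N_yu=\sum_{\emptyset\ne I\subset Q_y}\langle(\frd_y)_I\,u\rangle_I$ and $M_y=L_y-N_y$. The term indexed by $I$ vanishes unless $u$ depends on every site of $I$. Hence $N_y1=0$, the function $N_y\xi_{x'}$ is constant, and $\sum_yN_yu$ is a finite sum for local $u$. This sum is zero by \eqref{eq:inv}. Finally, $\langle N_yu\rangle_{Q_y}=\langle\frd_yu\rangle_{Q_y}=\langle L_yu\rangle_{Q_y}$.
\end{proof}

A \emph{block} is a pair $(y,O)$, where $O$ is a finite, possibly empty set disjoint from $Q_y$. In what follows, $I$ and $J$ run over the nonempty subsets of $Q_y$. By Lemma \ref{L:M}, for local $u,u'$,
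\begin{equation}\label{eq:blocks}
\langle u,Lu'\rangle=\sum_{(y,O)}\sum_{I,J}\langle u_{O\cup I},M_yu'_{O\cup J}\rangle,\qquad\|M_y\|\le C .
\end{equation}

Next we record what the Dirichlet form controls. For local $u$,
\[
\caD(u):=-\langle u,Lu\rangle=\sum_y\caD_y(u),\qquad
\caD_y(u)=\frac12\,\nu\Big(\sum_\beta\kappa(\si|_{Q_y},\beta)\big(u(\si^{y,\beta})-u(\si)\big)^2\Big).
\]
The form $\caD_y$ is bounded, involves only the spins in $Q_y$, and vanishes on functions that do not depend on them. Consequently
\begin{equation}\label{eq:Dblocks}
\caD_y(u)=\sum_{O\cap Q_y=\emptyset}\caD_y\Big(\sum_Iu_{O\cup I}\Big).
\end{equation}

For $x\notin O$ and $\psi\in\caH_O\otimes L_0^2(\pi)$, let $[\psi]_x\in\caH_{O\cup\{x\}}$ be obtained by placing the second factor at the site $x$. Given $u$, define $\psi(O,x)$ by
\[
u_{O\cup\{x\}}=[\psi(O,x)]_x .
\]
A bar denotes the orthogonal projection onto $\caH_O\otimes\caC$.

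\begin{lemma}[A priori bounds]\label{L:apriori}
For every $k\in\Z^d$ and every local $u$,
\begin{equation}\label{eq:grad}
\sum_z\ \sum_{O\not\ni z,\,z+k}\|\psi(O,z+k)-\psi(O,z)\|^2\le C_k\,\caD(u).
\end{equation}
For every block $(y,O)$ and every $\psi\in\caH_O\otimes L_0^2(\pi)$,
\begin{equation}\label{eq:cons}
\|\psi-\bar\psi\|^2\le C\,\caD_y\Big(\sum_{x\in Q_y}[\psi]_x\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $T_{z,z'}$ exchange the spins at $z$ and $z'$. As $T_{0,k}$ is a product of nearest-neighbour exchanges, Assumption \ref{A:exch} realizes it by moves and reversed moves inside a finite set $\Lambda_k$. On the finite-dimensional space $L^2(\pi^{\otimes\Lambda_k})$, the form $\|u\circ T_{0,k}-u\|^2$ thus vanishes wherever $\sum_{Q_y\subset\Lambda_k}\caD_y(u)$ does. So the first form is bounded by a multiple of the second. Integrating over the other spins and summing over translations gives
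\[
\sum_z\|u\circ T_{z,z+k}-u\|^2\le C_k\caD(u).
\]
The component of $u\circ T_{z,z+k}-u$ in $\caH_{O\cup\{z\}}$ is $[\psi(O,z+k)-\psi(O,z)]_z$, and \eqref{eq:grad} follows.

The nonnegative quadratic form $\zeta\mapsto\caD_0(\sum_{x\in Q}\zeta_x)$ on $L^2_0(\pi)$ has kernel exactly $\caC$. It therefore dominates $c\dist(\zeta,\caC)^2$. Expanding $\psi$ in an orthonormal basis of $\caH_O$ gives \eqref{eq:cons}.
\end{proof}

\section{Motion of the front}

Throughout this section $e$ is a unit vector, $B=B_e$, and $u$ is local with $\nu(u)=0$ and $\|u\|=1$. We abbreviate $\caD=\caD(u)$ and let $\varrho$ be the Euclidean diameter of $Q$. No constant depends on $e$.

\subsection{The Front is Isolated}

Let
\[
n(A)=\#\{x\in A:e\cdot x\ge B(A)-\varrho\},\qquad\caN=\sum_{A:\,n(A)\ge2}n(A)\|u_A\|^2 .
\]
Thus $\caN$ is the weight of the sets with several points near the front, counted with multiplicity.

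\begin{proposition}\label{P:isol}
$\caN\le C(\caD^{1/2}+\caD)$.
\end{proposition}

\begin{proof}
Call $(O,x)$ \emph{trailing} if $O\ne\emptyset$, $x\notin O$ and $B(O)-\varrho\le e\cdot x\le B(O)$. If $n(A)\ge2$, at least $n(A)-1\ge n(A)/2$ points $x\in A$ make $(A\setminus\{x\},x)$ trailing. Hence
\[
\caN\le2\sum_{(O,x)\text{ trailing}}\|\psi(O,x)\|^2 .
\]
We now move $x$ into the empty region ahead of $O$. Among the $2d$ vectors of length $\lfloor\varrho\sqrt d\rfloor+1$ along the coordinate axes, choose $k$ with $e\cdot k>\varrho$, and put $x_i=x+ik$. For every integer $\ell\ge1$, telescoping and Cauchy--Schwarz give
\[
\|\psi(O,x)\|^2\le\frac2\ell\sum_{i=1}^{\ell}\|\psi(O,x_i)\|^2+2\ell\sum_{i=0}^{\ell-1}\|\psi(O,x_{i+1})-\psi(O,x_i)\|^2 .
\]
Sum this over trailing pairs. For fixed $O$, the points $x$ lie in a slab of thickness $\varrho<e\cdot k$, so $(O,x_i)$ determines $x$ and $i$. By \eqref{eq:grad}, the second terms therefore add up to at most $C\ell\caD$.

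For $i\ge1$ we have $e\cdot x_i>B(O)$, so $x_i$ is the unique foremost point of $O\cup\{x_i\}$. This set thus determines $(O,x,i)$, and the first terms add up to at most $2/\ell$. We obtain $\caN\le C(\ell^{-1}+\ell\caD)$, and it remains to optimize over $\ell$.
\end{proof}

\subsection{The Front Carries Conserved Quantities}

Call a block $(y,O)$ \emph{active} if $B(O)<\max_{x\in Q_y}e\cdot x$, and \emph{clear} if $B(O)<\min_{x\in Q_y}e\cdot x$. In an inactive block $B(O\cup I)$ does not depend on $I$. In an active block it varies by at most $\varrho$, and every $x\in I$ satisfies $e\cdot x\ge B(O\cup I)-\varrho$. So a set $A$ can be written as $O\cup I$, with $(y,O)$ active, in at most $|Q|\,n(A)$ ways.

A triple $(y,O,I)$ with $(y,O)$ active is \emph{good} if the block is clear and $|I|=1$. Otherwise it is \emph{bad}. For a bad triple $n(O\cup I)\ge2$: either $|I|\ge2$, or a foremost point of $O$ is also within $\varrho$ of the front. It follows that
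\begin{equation}\label{eq:count}
\sum_{(y,O)\text{ active}}\sum_I\|u_{O\cup I}\|^2\le|Q|(1+\caN),\qquad
\sum_{(y,O,I)\text{ bad}}\|u_{O\cup I}\|^2\le|Q|\,\caN .
\end{equation}

\begin{lemma}\label{L:wave}
$\displaystyle\sum_{(y,O)\text{ clear}}\ \sum_{x\in Q_y}\|\psi(O,x)-\bar\psi(O,y)\|^2\le C(\caD+\caN)$.
\end{lemma}

\begin{proof}
With $\psi(O,y)$ in place of $\bar\psi(O,y)$, the sum is at most $C\caD$ by \eqref{eq:grad}. It remains to compare these two. For a clear block,
\[
\sum_{x\in Q_y}[\psi(O,y)]_x=\sum_Iu_{O\cup I}-\sum_{|I|\ge2}u_{O\cup I}+\sum_{x\in Q_y}[\psi(O,y)-\psi(O,x)]_x .
\]
By \eqref{eq:cons} and the boundedness of $\caD_y$,
\[
\|\psi(O,y)-\bar\psi(O,y)\|^2\le C\caD_y\Big(\sum_Iu_{O\cup I}\Big)+C\sum_{|I|\ge2}\|u_{O\cup I}\|^2+C\sum_{x\in Q_y}\|\psi(O,y)-\psi(O,x)\|^2 .
\]
Sum over clear blocks, using \eqref{eq:Dblocks}, \eqref{eq:count} and \eqref{eq:grad} for the three terms.
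\end{proof}

\subsection{Upper Bound on the Speed of the Front}

\begin{proposition}\label{P:speed}
If $0<\theta\le1$ and $\phi$ is $\theta$-slow, then
\[
\big\langle u,\big(\phi(B)L-L\phi(B)\big)u\big\rangle\le\sum_Ah\big(-\phi'(B(A))e\big)\|u_A\|^2+C\theta(\caD^{1/4}+\caD)+C\theta^2 .
\]
\end{proposition}

\begin{proof}
By \eqref{eq:blocks}, the left side equals
\[
\sum_{(y,O)\text{ active}}\sum_{I,J}\big[\phi(B(O\cup I))-\phi(B(O\cup J))\big]\langle u_{O\cup I},M_yu_{O\cup J}\rangle .
\]
The bracket is at most $\theta\varrho$ in absolute value. By \eqref{eq:count} and Cauchy--Schwarz, the terms involving a bad triple contribute at most $C\theta\sqrt{\caN(1+\caN)}$.

In the other terms the block is clear, $I=\{x\}$ and $J=\{x'\}$. The bracket is then $p_y\cdot(x-x')+O(\theta^2)$, where $p_y=\phi'(e\cdot y)e$. Dropping the $O(\theta^2)$ costs $C\theta^2(1+\caN)$. By Lemma \ref{L:wave}, replacing $\psi(O,x)$ and $\psi(O,x')$ by $\bar\psi(O,y)$ costs $C\theta\sqrt{(\caD+\caN)(1+\caN)}$. We are left with
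\begin{equation}\label{eq:main}
\sum_{(y,O)\text{ clear}}\ \sum_{x,x'\in Q_y}p_y\cdot(x-x')\,\big\langle[\bar\psi(O,y)]_x,M_y[\bar\psi(O,y)]_{x'}\big\rangle .
\end{equation}

For $\xi\in\caC$ we have $L_0\sum_{x'\in Q}\xi_{x'}=0$. Hence, by Lemma \ref{L:M},
\[
\sum_{x,x'\in Q}p\cdot(x-x')\langle\xi_x,M_0\xi_{x'}\rangle=-\sum_{x\in Q}\langle\xi_x,p\cdot\frj_\xi\rangle=-p\cdot\sfA(\xi,\xi)\le h(-p)\,\pi(\xi^2).
\]
Expanding $\bar\psi(O,y)$ in an orthonormal basis of $\caH_O$, we bound \eqref{eq:main} by
\[
\sum_{(y,O)\text{ clear}}h(-p_y)\|\bar\psi(O,y)\|^2 .
\]
Since $|h(-p_y)|\le C\theta$, Lemma \ref{L:wave} and Pythagoras allow us to remove the bar at a cost $C\theta(\caD+\caN)$.

For a clear block, $y$ is the unique foremost point of $A=O\cup\{y\}$, so $B(A)=e\cdot y$. Thus $(y,O)\mapsto A$ is injective on clear blocks. Its image contains every $A$ with $n(A)=1$, so adding the missing sets costs $C\theta\caN$. By Proposition \ref{P:isol}, all the errors together are at most $C\theta(\caD^{1/4}+\caD)+C\theta^2$.
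\end{proof}

\subsection{Proof of Lemma \ref{L:key}}

We may assume $\|u\|=1$. By \eqref{eq:blocks},
\[
\langle u,e^\Phi Le^{-\Phi}u\rangle=-\caD+\sum_{(y,O)}\sum_{I,J}\big(e^{\Delta}-1\big)\langle u_{O\cup I},M_yu_{O\cup J}\rangle,\qquad\Delta=\Phi(O\cup I)-\Phi(O\cup J).
\]
Here $|\Delta|\le2\theta\varrho$, and $\Delta=0$ unless the block is active for $e$ or for $-e$. By \eqref{eq:count} and Proposition \ref{P:isol}, used for both directions, replacing $e^\Delta-1$ by $\Delta$ costs at most $C\theta^2(1+\caD)$. The resulting sum is $\langle u,(\Phi L-L\Phi)u\rangle$. Applying Proposition \ref{P:speed} to $(e,\phi_+)$ and to $(-e,\phi_-)$, we get
\[
\langle u,e^\Phi Le^{-\Phi}u\rangle\le\langle u,Hu\rangle-\caD+C\theta(\caD^{1/4}+\caD)+C\theta^2 .
\]
Choose $\theta_0$ with $C\theta_0\le1/2$. The lemma follows, because $C\theta\caD^{1/4}-\caD/2\le C'\theta^{4/3}$ for all $\caD\ge0$. \qed

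\section{Localization of Conditional Expectations}

\subsection{A Weighted Bound on the Semigroup}

\begin{proposition}\label{P:semi}
Let $0<\theta\le\theta_0$, and let $\Phi,H$ be as in \eqref{eq:PhiH}. For local $u$ with $\nu(u)=0$,
\[
\|e^\Phi P_tu\|\le\exp\Big(t\sup_{A\neq\emptyset}H(A)+C\theta^{4/3}t\Big)\|e^\Phi u\| .
\]
\end{proposition}

\begin{proof}
Suppose first that $\phi_\pm$ are bounded. Lemma \ref{L:key}, applied to $e^\Phi u$, gives
\[
\langle e^{2\Phi}u,Lu\rangle\le\langle e^{2\Phi}u,(H+C\theta^{4/3})u\rangle .
\]
Since local functions form a core, this extends to all mean-zero functions in the domain of the generator. With $u_t=P_tu$ we obtain, for $s\le t$,
\begin{equation}\label{eq:gron}
\|e^\Phi u_t\|^2\le\|e^\Phi u_s\|^2+2\int_s^t\big\langle e^{2\Phi}u_{s'},(H+C\theta^{4/3})u_{s'}\big\rangle\,ds' .
\end{equation}

Given any $\theta$-slow $\phi$, define $\phi_m$ by $\phi_m(0)=\phi(0)$ and by clipping $\phi'(b)$ to the interval with endpoints $\pm\theta^2(m-|b|)_+$. Then $\phi_m$ is bounded and $\theta$-slow, $|\phi_m(b)|\le|\phi(0)|+\theta|b|$, and $\phi_m=\phi$ on any given compact set for large $m$.

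Let $\Phi^*$ be the weight with $\phi_\pm(b)=\sqrt{1+\theta^2b^2}$, which is $\theta$-slow. Apply \eqref{eq:gron} to its truncations and use $|H|\le C$, Gronwall's inequality and Fatou's lemma. This shows that $\|e^{\Phi^*}u_t\|$ is bounded on bounded time intervals. For general $\phi_\pm$, the truncated weights are all at most $\Phi^*$ plus a constant. So \eqref{eq:gron} passes to the limit $m\to\infty$ by dominated convergence, and Gronwall's inequality gives the claim.
\end{proof}

\subsection{An Application to Half-Spaces}

\begin{proof}[Proof of Theorem \ref{T:dom}]
By density we may take $g$ local, and we may subtract its mean. Use $\phi_+=0$ and $\phi_-(b)=\theta(b+s)$, so that $H=\theta h(e)$. Every set $A$ with $g_A\ne0$ has $\Phi(A)\le-\theta(h(e)t+r)$.

The function whose norm we must bound is the sum of the components $(P_tg)_A$ for which $A$ meets $\{e\cdot x\le s\}$. These sets have $\Phi(A)\ge0$. So the norm is at most
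\[
\|e^\Phi P_tg\|\le e^{-\theta r+C\theta^{4/3}t}\|g\| .
\]
For $\theta=\min\{\theta_0,(r/2Ct)^3\}$, the exponent is at most $-\theta r/2$.
\end{proof}

\begin{proof}[Proof of the bound in Theorem \ref{T:cone}]
Let $f$ and $g$ depend on sites within distance $r_0>0$ of the origin. We may assume $r\ge4r_0$, since otherwise the bound is trivial. By convexity there is a unit vector $e$ with $e\cdot x=th(e)+r$. Apply Theorem \ref{T:dom} to $\tau_xg$, with $s=r_0$ and with $r/2$ in place of $r$. The conditional expectation appearing there is independent of $f$, so the bound follows from Cauchy--Schwarz.
\end{proof}

\section{Time Reversal and Sharpness of the Cone}\label{S:adj}

\subsection{The Adjoint Process and Sum Rules}

Let $L_y^\dagger$ be defined like $L_y$, with the reversed rates $\kappa^\dagger(\beta,\alpha)=\kappa(\alpha,\beta)\nu(\alpha)/\nu(\beta)$. For local $f,g$,
\[
\langle f,L_yg\rangle=\langle L_y^\dagger f,g\rangle+\nu(\frd_yfg).
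\]
The last terms sum to $\nu(L(fg))=0$. Hence $\langle f,Lg\rangle=\sum_y\langle L_y^\dagger f,g\rangle$, and this extends to all $g$ in the domain of the generator.

\begin{lemma}\label{L:sum}
Let $\xi\in\caC$ with $\pi(\xi^2)=1$, and let $G_t(x)=\langle\xi_0,P_t\xi_x\rangle$. Then
\[
\sum_xG_t(x)=1,\qquad\sum_xx\,G_t(x)=t\,\sfA(\xi,\xi),\qquad\Big|\sum_xe^{ik\cdot x}G_t(x)\Big|\le1\quad(k\in\R^d).
\]
\end{lemma}

\begin{proof}
By the bound in Theorem \ref{T:cone}, all series below converge absolutely, and uniformly on bounded time intervals. Reversed moves conserve $\xi$. So for local $g$ of mean zero,
\[
\frac d{dt}\sum_z\langle\xi_z,P_tg\rangle=\sum_y\Big\langle L_y^\dagger\sum_{z\in Q_y}\xi_z,P_tg\Big\rangle=0 .
\]
Taking $g=\xi_0$ gives the first claim. Taking for $g$ the components of $\frj_\xi-\nu(\frj_\xi)$, we get
\[
\frac d{dt}\sum_xx\,G_t(x)=\sum_y\langle\xi_0,P_t\tau_y\frj_\xi\rangle=\sum_z\langle\xi_z,P_t\frj_\xi\rangle=\sfA(\xi,\xi).
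\]
The third sum is the limit of $\langle u,P_tu\rangle$, where $u=|\Lambda|^{-1/2}\sum_{x\in\Lambda}e^{ik\cdot x}\xi_x$ and the cube $\Lambda$ increases to $\Z^d$. Since $\|u\|=1$, the claim follows.
\end{proof}

\subsection{Proof of Theorem \ref{T:sharp}}

Since $G_t$ may change sign, the sum rules alone do not locate its mass. We combine them with the Fourier bound.

Suppose that $\sum_{e\cdot x>vt}|G_t(x)|\to0$ along a sequence of times $t\to\infty$. Fix $m>|v|+\max_{v'\in\caK}|v'|$. The bound in Theorem \ref{T:cone} gives $\sum_{|x|>mt}(1+|x|)|G_t(x)|\to0$. Define entire functions
\[
F_t(z)=\sum_{|x|\le mt,\ e\cdot x\le vt}G_t(x)\exp\big(z(e\cdot x/t-v)\big).
\]
By Lemma \ref{L:sum}, along our sequence,
\[
F_t(0)\to1,\qquad F_t'(0)\to h(e)-v,\qquad\sup_{\operatorname{Re}z=0}|F_t(z)|\le1+o(1).
\]
The numbers $e\cdot x/t-v$ lie in $[-2m,0]$. So each $F_t$ is bounded in the right half-plane, and $e^{2mz}F_t(z)$ is bounded in the left one. The Phragm\'en--Lindel\"of principle gives
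\[
|F_t(z)|\le(1+o(1))\,e^{2m\max\{-\operatorname{Re}z,\,0\}} .
\]
By Montel's theorem, a subsequence converges to an entire function $F$ with $F(0)=1$, $F'(0)>0$ and $|F|\le1$ on $[0,\infty)$. This is impossible. \qed

\medskip
The last assertion of Theorem \ref{T:cone} follows. If a closed convex set $\caK'$ does not contain $\caK$, there are $e$ and $v$ with $\sup_{v'\in\caK'}e\cdot v'<v<h(e)$. The bound of Theorem \ref{T:cone} with $\caK'$ in place of $\caK$ would make the sum in Theorem \ref{T:sharp} tend to zero.

\section{Spectral Gap and Limit Theorems for Supersonic Flow}\label{S:super}

We now prove Theorem \ref{T:super}. Constants may depend on $e$ and on the functional or defect under consideration.

\subsection{A Norm with a Spectral Gap}

Define a $\theta$-slow function by $\phi(-\infty)=0$ and $\phi'(b)=\min\{\theta,(\theta+\theta^2b)_+\}$. It is nondecreasing and equals $\frac12+\theta b$ for $b\ge0$. Put
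\[
\Phi(A)=\phi(B_e(A))-\phi(B_{-e}(A)),\qquad\Phi(\emptyset)=0 .
\]
This weight is large for sets lying downstream and small for sets lying upstream. In particular, for $s\ge0$,
\begin{equation}\label{eq:up}
\Phi(A)\le-\theta s\quad\text{if $A\subset\{e\cdot x\le0\}$ and $A$ meets $\{e\cdot x\le-s\}$.}
\end{equation}
For $A\neq\emptyset$, at least one of $B_e(A)$ and $B_{-e}(A)$ is nonnegative. Therefore
\[
H(A)=-v_*\big(\phi'(B_e(A))+\phi'(B_{-e}(A))\big)\le-v_*\theta .
\]
Fix $\theta\le\theta_0$ so small that $\gamma=v_*\theta-C\theta^{4/3}>0$, with $C$ from Proposition \ref{P:semi}.

Let $\caX$ be the complex Hilbert space of families $(u_A)$ with $\|u\|_\caX^2=\sum_Ae^{2\Phi(A)}\|u_A\|^2<\infty$. Local functions are dense in $\caX$. Write $\nu(u)=u_\emptyset$, and let $\Pi u=\nu(u)1$. By Proposition \ref{P:semi}, $P_t$ extends to a contraction on $\caX$ with
\begin{equation}\label{eq:gap}
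\|P_t-\Pi\|_\caX\le e^{-\gamma t}.
\end{equation}
The extension agrees with $P_t$ on $L^2(\nu)\cap\caX$, because conditional expectations on growing cubes converge in both norms. It is a weakly continuous contraction semigroup, hence strongly continuous.

\begin{lemma}\label{L:pert}
Fix a finite set $\Lambda$. For operators $V$ acting only on the spins in $\Lambda$, the semigroup $P_t^V$ generated by $L+V$ extends to $\caX$. If $V$ is small enough, then
\[
\|P_t^V-e^{t\lambda(V)}\Pi_V\|_\caX\le Ce^{-\gamma t/2},\qquad|\lambda(V)|\le\gamma/4 .
\]
The number $\lambda(V)$ and the rank-one projection $\Pi_V$ are analytic in $V$, with $\lambda(0)=0$ and $\Pi_0=\Pi$.
\end{lemma}

\begin{proof}
For $O\cap\Lambda=\emptyset$, the operator $V$ preserves the sum of the spaces $\caH_{O\cup A}$ with $A\subset\Lambda$. On this sum $\Phi$ varies by at most a constant independent of $O$, because $\phi\ge0$ and
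\[
\phi(B_{\pm e}(O\cup A))=\max\{\phi(B_{\pm e}(O)),\phi(B_{\pm e}(A))\}.
\]
So $V$ is bounded on $\caX$. The Dyson series for $P_t^V$ thus converges in $\caX$ as well as in $L^2(\nu)$, and is analytic in $V$.

By \eqref{eq:gap}, $P_1$ has the simple eigenvalue $1$, and the rest of its spectrum lies in the disc of radius $e^{-\gamma}$. Analytic perturbation theory \cite[Chapter VII]{Kato} gives a simple eigenvalue $e^{\lambda(V)}$ of $P_1^V$, with projection $\Pi_V$. The rest of the spectrum stays inside the circle of radius $e^{-\gamma/2}$, on which the resolvent is uniformly bounded. This proves the estimate for integer $t$. The semigroup commutes with $\Pi_V$, acts on its range as $e^{t\lambda(V)}$, and is uniformly bounded for $t\le1$. The estimate for all $t$ follows.
\end{proof}

\subsection{Finite-Dimensional Distributions and Tightness}

We use the classical spectral method \cite{HH}. By the Feynman--Kac formula,
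\[
\E\big[e^{zX_t}u(\si_t)\,\big|\,\si_0\big]=P_t^{V(z)}u(\si_0),
\]
where
\[
V(z)u(\si)=zf(\si)u(\si)+\sum_{y,\beta}\kappa(\si|_{Q_y},\beta)\big(e^{zg(y,\si|_{Q_y},\beta)}-1\big)u(\si^{y,\beta}).
\]
This operator acts on a fixed finite set, is entire in $z$, and vanishes at $z=0$. Write $\lambda(z)$ for $\lambda(V(z))$. On a small complex disc, Lemma \ref{L:pert} gives
\[
\E e^{zX_t}=e^{t\lambda(z)}\big(\nu(\Pi_{V(z)}1)+O(e^{-\gamma t/4})\big).
\]
The bracket is close to $1$ for large $t$, so $t^{-1}\log\E e^{zX_t}\to\lambda(z)$. By Cauchy's estimates, the $k$-th cumulant of $X_t$ is $t\lambda^{(k)}(0)+O(1)$. In particular $\lambda''(0)\ge0$, and stationarity gives $\E X_t=t\lambda'(0)$.

Let $0=t_0<\dots<t_m$ and $z_k=is_k/\sqrt n$ with $s_k\in\R$. The Markov property gives
\[
\E\exp\Big(\sum_kz_k(X_{nt_k}-X_{nt_{k-1}})\Big)=\nu\Big(P^{V(z_1)}_{n(t_1-t_0)}\cdots P^{V(z_m)}_{n(t_m-t_{m-1})}1\Big).
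\]
The $k$-th factor is $e^{n(t_k-t_{k-1})\lambda(z_k)}(\Pi+o(1))$ in operator norm, and
\[
n\lambda(z_k)=is_k\sqrt n\,\lambda'(0)-\tfrac12s_k^2\lambda''(0)+o(1).
\]
So the centred finite-dimensional distributions converge to those of a Brownian motion with variance $\lambda''(0)$.

The cumulant bounds also give $\E(X_t-\E X_t)^4\le Ct^2$ for $t\ge1$. By stationarity and Kolmogorov's criterion, the rescaled linear interpolations between integer times are tight. The oscillation of $X$ over a unit time interval is at most $C(1+Z)$, where $Z$ is a Poisson variable of fixed mean. Its maximum over $n$ intervals is therefore $o(\sqrt n)$ in probability. This proves part 1.

\subsection{An Application to the Current}

Let $d=1$, $e=1$, and let $V$ be the operator above for $X=J(\xi)$ and $z=1$. It is small when $\xi$ is small, and then the left side of \eqref{eq:fcs} is $\lambda(V)$. We find this eigenvalue by exhibiting the eigenvector. It is a two-sided product measure, as in the exact generating function identities of \cite{EJS,LS}.

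Translate each component $\frd_I$ so that its leftmost site is $0$. This changes $\frd$ by a discrete gradient, and by \eqref{eq:inv} the translated components sum to zero. Hence
\[
\frd=\tau_1\frb-\frb
\]
for a function $\frb$ of the sites $0,\dots,R-2$. Moves in $Q$ preserve the density of $\nu_{s\xi}$ with respect to $\nu$ on $Q$, so $\nu_{s\xi}(L_0u)=\nu_{s\xi}(\frd u)$ for all local $u$. With covariances taken under $\nu_{s\xi}$,
\[
\nu_{s\xi}(\frj_\xi)=\sum_xx\Cov(\xi_x,\tau_1\frb-\frb)=\sum_x\Cov(\xi_x,\frb)=\frac d{ds}\nu_{s\xi}(\frb).
\]
The right side of \eqref{eq:fcs} is thus $\lambda_*:=\nu_\xi(\frb)-\nu(\frb)$.

Let $\chi=e^\xi/\pi(e^\xi)$ and $\Psi_n=\prod_{-n<x\le0}\chi_x$. Take $\xi$ so small that $q:=e^{-\theta}\pi(\chi^2)^{1/2}<1$. By \eqref{eq:up},
\[
\|\Psi_{n+1}-\Psi_n\|_\caX\le e^{-\theta n}\|\Psi_n(\chi_{-n}-1)\|\le Cq^n .
\]
So $\Psi_n$ converges in $\caX$ to some $\Psi$ with $\nu(\Psi)=1$.

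Consider $(L+V)\Psi_n$ for $n>2R$. A move across the bond $(0,1)$ that increases $J(\xi)$ by $a$ multiplies $\Psi_n$ by $e^{-a}$. This cancels the factor $e^a$ in $L+V$, so such boxes contribute nothing. Boxes inside $(-n,0]$, or disjoint from it, do not change $\Psi_n$. Only the boxes containing the bond $(-n,-n+1)$ remain, and
\[
(L+V)\Psi_n=\Psi_{n-R}\;\tau_{-n}\Gamma,\qquad\Gamma=\sum_{y=2-R}^0L_y\Theta,\qquad\Theta=\prod_{x=1}^R\chi_x .
\]
The mean of $\Gamma$ telescopes:
\[
\nu(\Gamma)=\sum_{y=2-R}^0\nu(\Theta\,\frd_y)=\nu\big(\Theta(\tau_1\frb-\tau_{2-R}\frb)\big)=\lambda_* .
\]
The functions $\Psi_{n-R}$ and $\tau_{-n}\Gamma$ depend on disjoint sets of sites. Hence \eqref{eq:up} gives $\|\Psi_{n-R}(\tau_{-n}\Gamma-\lambda_*)\|_\caX\le Cq^n$, and so $(L+V)\Psi_n\to\lambda_*\Psi$ in $\caX$. Passing to the limit in
\[
P_t^V\Psi_n=\Psi_n+\int_0^tP_s^V(L+V)\Psi_n\,ds
\]
yields $P_t^V\Psi=e^{t\lambda_*}\Psi$. For small $\xi$ we have $|\lambda_*|<\gamma/2$, so Lemma \ref{L:pert} forces $\lambda(V)=\lambda_*$. This proves part 2.

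\subsection{An Application to Defects}

The modified generator is $L+V$, where $V$ is small, acts on a fixed finite set, and is affine in the modified rates. Since $P_t^V1=1$, Lemma \ref{L:pert} gives $\lambda(V)=0$ and
\[
|\nu(P_t^Vf)-\nu(\Pi_Vf)|\le Ce^{-\gamma t/2}\|f\|_\caX
\]
for local $f$. The laws $\nu P_t^V$ therefore converge to a probability measure $\mu$ with $\mu(f)=\nu(\Pi_Vf)$. This measure is invariant by the Feller property, and $\mu(f)$ is analytic in $V$. If $f$ depends only on sites with $e\cdot x\le-s\le0$, then \eqref{eq:up} gives
\[
|\mu(f)-\nu(f)|\le C\|f-\nu(f)\|_\caX\le Ce^{-\theta s}\|f\| .
\]
This proves part 3 and completes the proof of Theorem \ref{T:super}. \qed

\end{document}
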